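\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\newtheorem{lcorollary}[ltheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\ba}{\mathbf a}
\newcommand{\bh}{\mathbf h}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}
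\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}

\title[Simplicity without fiber bunching]{Simplicity of Lyapunov spectrum without fiber bunching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37H15, 37D25, 37C20}
\keywords{Lyapunov exponents, linear cocycles, non-uniform hyperbolicity, invariance principle}

\begin{document}

\begin{abstract}
We show that an open and dense set of H\"older, or smoother, linear cocycles over a non-atomic ergodic hyperbolic measure with local product structure has simple Lyapunov spectrum. No bunching is assumed, so this proves the genericity conjectured by Viana. The result extends to semisimple groups. The exceptional set is covered by countably many Lipschitz graphs of any prescribed codimension. An example shows that it need not be locally covered by finitely many submanifolds of codimension two.
\end{abstract}

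\maketitle

\section{Introduction}

Lyapunov exponents record the growth rates of vectors under long products of matrices. When the matrices are read along the orbits of a chaotic system, one expects these rates to be as distinct as possible. For independent matrices this was confirmed by Furstenberg \cite{Fur63}, Guivarc'h and Raugi \cite{GR86}, and Gol'dsheid and Margulis \cite{GM89}. For generic continuous cocycles it fails, by a theorem of Bochi \cite{Boc02}. For H\"older cocycles over hyperbolic systems there are two basic questions:
\begin{enumerate}[$\circ$]
\item Does a typical cocycle have \emph{at least two} different exponents?
\item Does a typical cocycle have \emph{simple spectrum}, that is, no repeated exponent?
\end{enumerate}

Viana \cite{Via08}, extending \cite{BGV03}, answered the first question over every non-atomic ergodic hyperbolic measure with local product structure. He showed that the good cocycles contain an open and dense set, and that the bad ones are locally contained in finite unions of closed submanifolds of arbitrarily large codimension. He conjectured \cite[p.~648]{Via08} that his results remain true for the second question. The first question was later settled for semisimple groups by Bessa et al.\ \cite{BBCMVX}.

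The known answers to the second question assume \emph{fiber bunching}: the cocycle must be close to conformal, compared with the hyperbolicity of the base. Under this hypothesis, Bonatti and Viana \cite{BoV04} treated uniformly hyperbolic systems, and Avila and Viana \cite{AvV07} gave a criterion over countable shifts. The work closest to ours is by Backes, Poletti and Varandas \cite{BPV}, who proved open and dense simplicity among fiber-bunched cocycles over hyperbolic $u$-Gibbs measures. Marin, Obata and Poletti \cite{MOP} obtained a criterion which also covers equilibrium states, again for fiber-bunched cocycles. Here we remove the hypothesis.

\begin{theorem}
Over a non-atomic ergodic hyperbolic measure with local product structure, an open and dense set of H\"older linear cocycles has simple Lyapunov spectrum.
\end{theorem}

The precise statements are in Section~\ref{s.def}. They include the symplectic case, where simplicity was expected by Bessa and Varandas \cite{BeV}. They also address the codimension part of the conjecture. That part is true with countable unions of Lipschitz graphs, and false with locally finite unions of submanifolds. As in \cite{BPV}, all cocycles act on product bundles.

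\section{Definitions and Statements}\label{s.def}

Throughout, $f$ is a bi-Lipschitz homeomorphism of a compact metric space $M$, and $\mu$ is an invariant probability measure, ergodic unless we say otherwise.

\subsection{Linear cocycles and Lyapunov exponents}
Let $\K=\R$ or $\mathbb C$. For a continuous $A:M\to GL(d,\K)$ and $n\geq0$, put $A^n(x)=A(f^{n-1}x)\cdots A(x)$ and $A^{-n}(x)=A^n(f^{-n}x)^{-1}$. We list the Lyapunov exponents with multiplicity, $\lambda_1(A)\ge\dots\ge\lambda_d(A)$. The spectrum is \emph{simple} if all these inequalities are strict.

\subsection{Hyperbolic measures and product structure}
Suppose for a moment that $f$ is a $C^{1+\beta}$ diffeomorphism of a closed manifold and that $\mu$ is \emph{hyperbolic}, that is, $Df$ has no zero exponent. Almost all of $M$ is then covered by countably many \emph{rectangles} $R=\Phi(U\times S)$. Here $\Phi(u,s)=W^s_{\rm loc}(u)\cap W^u_{\rm loc}(s)$ is the homeomorphism formed with the local invariant manifolds of nearby points of one Pesin block; see \cite{BaP07,Via08}. There are $C_0,\tau>0$ such that, for $n\ge0$,
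\begin{equation}\label{e.contract}
\begin{split}
\dist\big(f^n\Phi(u,s),f^n\Phi(u,s')\big)&\le C_0e^{-\tau n},\\
\dist\big(f^{-n}\Phi(u,s),f^{-n}\Phi(u',s)\big)&\le C_0e^{-\tau n}.
\end{split}
\end{equation}
The measure has \emph{local product structure} if its restriction to each of these rectangles is equivalent to the product of its two marginals. The same definition applies to uniformly hyperbolic homeomorphisms, where finitely many rectangles cover $M$. The measure is \emph{$u$-Gibbs} if its conditional measures on unstable manifolds are absolutely continuous.

We only need the following weaker property, which makes sense on any $M$.

\begin{definition}
The measure $\mu$ has a \emph{product block} if there are non-atomic standard probability spaces $(U,\nu^u)$ and $(S,\nu^s)$, a Borel set $Z\subset U\times S$ of positive product measure, and an injective Borel map $\Phi:Z\to M$, such that \eqref{e.contract} holds wherever it is defined and $\Phi_*\big((\nu^u\times\nu^s)|_Z\big)\ll\mu$.
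\end{definition}

\begin{lemma}\label{l.block}
A non-atomic hyperbolic measure which has local product structure, or is $u$-Gibbs, has a product block in each rectangle of positive measure.
\end{lemma}

\begin{proof}
In both cases $\mu|_R$ is absolutely continuous with respect to a product measure. In the $u$-Gibbs case this follows from the absolute continuity of stable holonomies \cite{BaP07}, with volume as the first factor. Each set $\Phi(\{u\}\times S)$ is $\mu$-null. Otherwise its forward iterates, which have fixed measure and shrinking diameter, would accumulate at an atom. The same holds for $\Phi(U\times\{s\})$. So we may delete the atoms of the two factors and take for $Z$ the set where the density is positive.
\end{proof}

\subsection{Spaces of cocycles}
Fix an integer $r\ge0$ and $\alpha\in[0,1]$ with $r+\alpha>0$, taking $r=0$ if $M$ is not a manifold. Let $G$ be a closed group of matrices, with Lie algebra $\fg$ and identity component $G^0$. The space $C^{r,\alpha}(M,G)$ carries the usual $C^{r,\alpha}$ topology. It is a Banach manifold modelled on $\cV=C^{r,\alpha}(M,\fg)$, with charts
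$$
\cU\ni v\mapsto e^vA_0,\qquad A_0\in C^{r,\alpha}(M,G).
$$
Here $\cU\subset\cV$ consists of the maps with values in a fixed small open ball on which $\exp$ is a diffeomorphism. Countably many charts cover the space, because it is separable in the uniform topology.

A \emph{Lipschitz graph of codimension $\ell$} in $\cV$ is a set $\{y+\varphi(y):y\in Y\}$, where $\cV=Y\oplus W$, $Y$ is closed, $\dim W=\ell$, and $\varphi:Y\to W$ is Lipschitz.

\begin{definition}
A set of cocycles has \emph{$\sigma$-infinite codimension} if, in every chart and for every $\ell\ge1$, it is contained in a countable union of Lipschitz graphs of codimension $\ell$.
\end{definition}

Such a set is meager. A generic $C^1$ family $[0,1]^p\to\cU$ misses it altogether, since for $\ell>p$ almost every translate of a family along $W$ misses a given graph.

\subsection{Main theorems}

\begin{ltheorem}\label{t.A}
Let $f$ be a $C^{1+\beta}$ diffeomorphism of a closed manifold. Let $\mu$ be a non-atomic ergodic hyperbolic measure which has local product structure or is $u$-Gibbs. Let $G$ be $GL(d,\K)$, $SL(d,\K)$ or $Sp(2d,\R)$. Then the cocycles with simple Lyapunov spectrum contain an open and dense subset of $C^{r,\alpha}(M,G)$. The cocycles whose spectrum is not simple form a set of $\sigma$-infinite codimension.
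\end{ltheorem}

Atoms must be excluded, as a fixed point with non-real eigenvalues shows. We deduce Theorem~\ref{t.A} from a statement about the top exponent. Recall that a linear map is \emph{proximal} if it has a unique eigenvalue of maximal modulus and this eigenvalue is simple.

\begin{ltheorem}\label{t.B}
Let $\mu$ be an ergodic measure with a product block. Let $\rho:G\to GL(V)$ be a continuous real representation, with $2\le\dim V<\infty$, such that $\rho(G^0)$ is irreducible and contains a proximal element. Then
$$
\cN=\{A\in C^{r,\alpha}(M,G):\lambda_1(\rho A)=\lambda_2(\rho A)\}
$$
is nowhere dense and has $\sigma$-infinite codimension.
\end{ltheorem}

\begin{lcorollary}\label{c.C}
\begin{enumerate}[{\rm(1)}]
\item Let $\mu$ be as in Theorem~\ref{t.B}, and let $G$ be the group of real points of a connected semisimple algebraic group. Outside a nowhere dense set of $\sigma$-infinite codimension, the Lyapunov vector of $A$ lies in the interior of the Weyl chamber.
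\item Let $G$ be as in Theorem~\ref{t.A}, and let $\mu$ be a non-atomic hyperbolic measure with local product structure, not necessarily ergodic. Outside a set of $\sigma$-infinite codimension, the spectrum is simple at almost every point. For a uniformly hyperbolic homeomorphism this set is also nowhere dense.
\end{enumerate}
\end{lcorollary}

\begin{ltheorem}\label{t.D}
Let $G=GL(4,\R)$ or $SL(4,\R)$. There are a mixing subshift of finite type $\Sigma$, a fully supported Markov measure, and a cocycle $A_*\in C^{0,1}(\Sigma,G)$ with non-simple spectrum, with the following property. In no neighborhood of $A_*$ are the cocycles with non-simple spectrum contained in a finite union of closed $C^1$ submanifolds of codimension at least two.
\end{ltheorem}

The proof of Theorem~\ref{t.B} has three ingredients. First, the top Oseledets space always carries measurable holonomies, and Ledrappier's invariance principle \cite{Led86} applies to them. This is known: it goes back to Ruelle \cite{Rue79} and is developed in \cite{EM18} and \cite[Appendix~B]{BEFR}. We prove the version we need. Second, these holonomies obey a Taylor estimate in the cocycle, on any set of cocycles which share their Oseledets estimates along the relevant orbits. Third, a multiple exponent forces algebraic relations among the holonomies around loops of stable and unstable sets, and we break these by perturbing at one vertex. This last idea comes from \cite{BGV03,Via08}, where the loops pass through periodic points. Our loops have typical vertices, so no coding or closing lemma is needed.

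\section{Preliminaries}

\subsection{Regular sequences}
Let $V$ be a Euclidean space. For a sequence $\ba=(a_n)_{n\ge1}$ in $GL(V)$, write $a_{m,n}=a_{m+1}\cdots a_n$, with $a_{n,n}=I$. Fix parameters $k\in\mathbb N$, $\lambda\in\R$, $K\ge1$ and $\gamma,\kappa,\eps$ with $0<20\eps\le\min\{\gamma,\kappa\}$.

\begin{definition}
The sequence $\ba$ is \emph{regular} if $\|a_n^{\pm1}\|\le K$ and there are projections $P_n$ of rank $k$ such that $P_{n-1}a_n=a_nP_n$ and, for $0\le m\le n$,
\begin{gather*}
\|a_{m,n}\|\le Ke^{\lambda(n-m)+\eps n},\qquad
\|a_{m,n}^{-1}P_m\|\le Ke^{-\lambda(n-m)+\eps n},\\
\|a_{m,n}(I-P_n)\|\le Ke^{(\lambda-\gamma)(n-m)+\eps n}.
\end{gather*}
A pair $(\ba,\ba')$ is \emph{admissible} if $\ba$ is regular, $\|(a_n')^{\pm1}\|\le K$ and $\|a'_n-a_n\|\le Ke^{-\kappa n}$.
\end{definition}

We put $E(\ba)=P_0V$. The last two inequalities give
\begin{equation}\label{e.E}
E(\ba)=\{v:\|a_{0,n}^{-1}v\|=O(e^{(\gamma/2-\lambda)n})\},
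\end{equation}
so this space does not depend on the choice of the projections.

Let $B:M\to GL(V)$ be continuous, with top exponent $\lambda$ of multiplicity $k$. Let $E_x$ be the top Oseledets space and $F_x$ the sum of the others. Let $\gamma>0$ be at most the gap between $\lambda$ and the next exponent, if there is one. The \emph{backward} and \emph{forward sequences} of $x$ are
$$
\big(B(f^{-n}x)\big)_{n\ge1}\qquad\text{and}\qquad\big(B(f^{n-1}x)^T\big)_{n\ge1}.
$$
The theorem of Oseledets, in its tempered form \cite{BaP07}, provides an invariant set $M_{\rm reg}$ of full measure with the following property. For $x\in M_{\rm reg}$ and every small $\eps$, both sequences are regular for some $K$, with the Oseledets projections and their transposes as the $P_n$. The spaces $E(\ba)$ are $E_x$ and $F_x^\perp$ respectively. The same is true if $\lambda$ is replaced by any number within $\eps/2$ of it.

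\subsection{Two classical results}

\begin{theorem}[Ledrappier \cite{Led86}; see also \cite{AV10}]\label{t.led}
Let $T$ be an ergodic automorphism of a standard probability space. Let $\cB_0$ be a $\sigma$-algebra such that $T^{-1}\cB_0\subset\cB_0$ and the $T^n\cB_0$ generate mod $0$. Let $L$ be a $\cB_0$-measurable $GL(k,\R)$-cocycle, with $\log\|L^{\pm1}\|$ integrable and all exponents equal. Then every measurable family of probability measures on $\PP(\R^k)$ with $L(x)_*m_x=m_{Tx}$ almost everywhere is $\cB_0$-measurable mod $0$.
\end{theorem}

\begin{lemma}[Furstenberg \cite{Fur63}]\label{l.fur}
A subgroup of $GL(k,\R)$ which preserves a probability measure on $\PP(\R^k)$ either preserves a finite union of nonzero proper subspaces, or preserves a positive definite quadratic form up to scalars.
\end{lemma}

\subsection{Grids}
Fix a product block and $N\geq1$. A \emph{grid} is a point $\omega=(u_0,u_1,s_0,\dots,s_N)$ such that $(u_i,s_b)\in Z$ for all $i$ and $b$. Its \emph{vertices} are $x_{ib}=\Phi(u_i,s_b)$. Vertices with the same $i$ are forward asymptotic, and vertices with the same $b$ are backward asymptotic.

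Let $\bP$ be the product measure restricted to the set of grids. Its mass is at least $(\nu^u\times\nu^s)(Z)^{2N+2}>0$, by two applications of Jensen's inequality. The law of each vertex is absolutely continuous with respect to $\mu$. If $i\ne i'$ and $b\ne b'$, the law of $(x_{ib},x_{i'b'})$ is absolutely continuous with respect to $\mu\times\mu$.

\begin{lemma}\label{l.rec}
For almost every grid there are $c,p>0$ such that
$$
\dist(f^nx_{ib'},x_{1b})\ge c(1+|n|)^{-p}\qquad\text{whenever }(n,i,b')\ne(0,1,b).
$$
\end{lemma}

\begin{proof}
Given $o\in M$, almost every $\varrho>0$ satisfies $\sum_n\mu\{x:|\dist(x,o)-\varrho|\le n^{-2}\}<\infty$, as one sees by integrating in $\varrho$. For such $\varrho$ the sphere is null, and almost every $x$ satisfies
\begin{equation}\label{e.thin}
|\dist(f^nx,o)-\varrho|>n^{-2}\quad\text{for large }|n|.
\end{equation}
Choose countably many such balls separating points. Each defines a partition $\cP$ into two sets.

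If $\cP$ has zero entropy then, on a set of full measure, $\cP(x)$ is determined by $(\cP(f^nx))_{n\ge n_0}$ for every $n_0$. By \eqref{e.thin}, two typical points which are exponentially forward asymptotic then lie in the same element of $\cP$. This cannot hold for all our partitions, since $x_{00}\ne x_{01}$ almost surely. So one of them has entropy $h>0$.

Let $L>1$ be a Lipschitz constant of $f^{\pm1}$. By \eqref{e.thin}, for almost every $x$ and large $j$, the ball of radius $(2L)^{-j}$ about $x$ lies in the element of $\bigvee_{n<j}f^{-n}\cP$ containing $x$. By the Shannon--McMillan--Breiman theorem, this element has measure at most $e^{-hj/2}$ for large $j$. By the Ornstein--Weiss theorem \cite{OW93}, for large $j$ the orbit of $x$ does not return to it at any time in $[j,e^{hj/2}]$. The same applies to $f^{-1}$. Hence, for a large constant $p$ and almost every $x$, we have for large $|n|$
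$$
\dist(f^nx,x)\ge|n|^{-p}\qquad\text{and}\qquad\mu\{y:\dist(y,x)<|n|^{-p}\}\le n^{-2}.
$$
By Borel--Cantelli, also $\dist(f^ny,x)\ge|n|^{-p}$ for large $|n|$ and $\mu\times\mu$-almost every $(x,y)$.

As $n\to+\infty$, or as $n\to-\infty$, the orbit of any vertex is exponentially asymptotic either to the orbit of $x_{1b}$, or to that of some $x_{0b''}$ with $b''\neq b$. This proves the inequality for large $|n|$.

It remains to see that $f^nx_{ib'}\ne x_{1b}$ almost surely. If $(i,b')=(1,b)$, this holds because $\mu$ has positive entropy and so is aperiodic. Otherwise one of the variables $u_1,s_b$ does not occur in $x_{ib'}$. By injectivity, at most one value of that variable gives equality when the others are fixed.
\end{proof}

\section{Invariant holonomies}

In Lemmas~\ref{l.hol} and~\ref{l.taylor}, $C$ denotes constants depending only on the parameters.

\subsection{Construction}

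\begin{lemma}\label{l.hol}
Let $(\ba,\ba')$ be admissible, $v\in E(\ba)$ and $v_n=a_{0,n}^{-1}v$. Then the limit
\begin{equation}\label{e.H}
Hv=\lim_{n\to\infty}a'_{0,n}v_n=v+\sum_{n\ge1}a'_{0,n-1}(a'_n-a_n)v_n
\end{equation}
exists. Moreover:
\begin{enumerate}[{\rm(a)}]
\item $\|a'_{m,n}\|\le Ce^{\lambda(n-m)+\eps n}$;
\item $\|(a'_{0,m})^{-1}Hv-v_m\|\le Ce^{-(\lambda+\kappa-2\eps)m}\|v\|$;
\item $C^{-1}\|v\|\le\|Hv\|\le C\|v\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $m$ and put $t_n=e^{-\lambda(n-m)-\eps n}\|a'_{m,n}\|$. The identity
\begin{equation}\label{e.tel}
a'_{m,n}=a_{m,n}+\sum_{j=m+1}^na'_{m,j-1}(a'_j-a_j)a_{j,n}
\end{equation}
gives $t_n\le K+C\sum_{j=m+1}^ne^{(\eps-\kappa)j}t_{j-1}$. The discrete Gronwall inequality yields (a). Next,
$$
\lim_{n\to\infty}a'_{m,n}v_n=v_m+\sum_{n>m}a'_{m,n-1}(a'_n-a_n)v_n,
$$
and the $n$-th term has norm at most $Ce^{-\lambda m-(\kappa-2\eps)n}\|v\|$. This proves convergence, (b), and the upper bound in (c). Finally, $\|v_m\|\ge K^{-1}e^{-(\lambda+\eps)m}\|v\|$. So for some $m$ depending only on the parameters, the right side of (b) is at most $\|v_m\|/2$. Then $\|Hv\|\ge K^{-m}\|v_m\|/2$, which gives the lower bound.
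\end{proof}

Suppose that the backward sequences of $x,y\in M_{\rm reg}$ are exponentially asymptotic, and denote the map $H$ by $H^u_{xy}$. By (b), $w=H^u_{xy}v$ satisfies
$$
\limsup_{n\to\infty}\frac1n\log\|B^{-n}(y)w-B^{-n}(x)v\|<-\lambda .
$$
It follows that $w\in E_y$. The inequality characterizes $w$, since no nonzero vector has backward exponent below $-\lambda$. Therefore the \emph{unstable holonomies} $H^u_{xy}:E_x\to E_y$ satisfy
\begin{equation}\label{e.coc}
H^u_{xx}=I,\qquad H^u_{yz}H^u_{xy}=H^u_{xz},\qquad H^u_{fx,fy}B(x)=B(y)H^u_{xy}.
\end{equation}
Forward sequences give in the same way maps $H^*_{xy}:F_x^\perp\to F_y^\perp$. The inner product puts $E_x$ and $F_x^\perp$ in duality. We define the \emph{stable holonomy} $H^s_{xy}:E_x\to E_y$ by $\langle H^s_{xy}v,H^*_{xy}w\rangle=\langle v,w\rangle$. It also satisfies \eqref{e.coc}.

\subsection{Dependence on the cocycle}
Fix a linear map $J:V\to\R^k$ with $\|J\|\le K$. Call an admissible pair $p=(\ba,\ba')$ \emph{$J$-admissible} if $J|_{E(\ba)}$ has an inverse $\iota:\R^k\to E(\ba)$ with $\|\iota\|\le K$. In this case put $\vartheta(p)=(\iota,H\iota)$. We measure perturbations in the norm
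$$
|(\bh,\bh')|=\sup_{n\ge1}e^{-\eps n}\big(\|h_n\|+e^{\kappa n}\|h'_n-h_n\|\big).
$$

\begin{lemma}\label{l.taylor}
For each $J$-admissible $p$ there is a linear map $D_p$, defined on the pairs of finite norm, such that $\|D_p\|\le C$ and
$$
\|\vartheta(\tilde p)-\vartheta(p)-D_p(\tilde p-p)\|\le C|\tilde p-p|^2
$$
for every $J$-admissible $\tilde p$. The first component of $D_p(\bh,\bh')$ depends only on $\ba$ and $\bh$. If $\bh=0$, $h'_1=Xa'_1$ with $X\in\End(V)$, and $h'_n=0$ for $n\ge2$, then $D_p(\bh,\bh')=(0,XH\iota)$.
\end{lemma}

\begin{proof}
We first solve a linear problem. Let $\eps\le\eta\le4\eps$, and let $r_n:\R^k\to V$ satisfy $\|r_n\|\le e^{(\eta-\lambda)n}$. The system
$$
y_{n-1}=a_ny_n+r_n\quad(n\geq1),\qquad Jy_0=0
$$
is solved by $y_m=y^E_m+y^F_m$, where
$$
y^F_m=\sum_{n>m}a_{m,n-1}(I-P_{n-1})r_n,\qquad
y^E_m=-a_{0,m}^{-1}\iota Jy_0^F-\sum_{n=1}^ma_{n-1,m}^{-1}P_{n-1}r_n .
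$$
Regularity gives $\|y_m\|\le Ce^{(\eta+\eps-\lambda)m}$. By \eqref{e.E}, this is the only solution which is $O(e^{(\gamma/2-\lambda)m})$. We denote it by $\cG r$.

Write $\tilde p-p=(\bh,\bh')$ and $\delta=|\tilde p-p|$, and mark with a tilde the objects attached to $\tilde p$. Put
$$
q_n=a_{0,n}^{-1}\iota,\qquad\Pi_n=a'_{0,n},\qquad c_n=a'_n-a_n,
$$
so that $\iota=q_0$ and
\begin{equation}\label{e.series}
H\iota=q_0+\sum_{n\ge1}\Pi_{n-1}c_nq_n .
\end{equation}
We expand the three factors.

Since $\tilde q_{n-1}=a_n\tilde q_n+h_n\tilde q_n$ and $J\tilde q_0=Jq_0$, we have $\tilde q-q=\cG(h\tilde q)$. Define $\dot q=\cG(hq)$. Then $\tilde q-q-\dot q=\cG(h(\tilde q-q))$, and hence
$$
\|\tilde q_n-q_n\|+\|\dot q_n\|\le C\delta e^{(3\eps-\lambda)n},\qquad
\|\tilde q_n-q_n-\dot q_n\|\le C\delta^2e^{(5\eps-\lambda)n}.
$$
As in \eqref{e.tel}, $\tilde\Pi_n-\Pi_n=\sum_{j=1}^n\tilde\Pi_{j-1}h'_ja'_{j,n}$. Define $\dot\Pi_n=\sum_{j=1}^n\Pi_{j-1}h'_ja'_{j,n}$. Lemma~\ref{l.hol}(a) gives
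$$
\|\tilde\Pi_n-\Pi_n\|+\|\dot\Pi_n\|\le C\delta e^{(\lambda+3\eps)n},\qquad
\|\tilde\Pi_n-\Pi_n-\dot\Pi_n\|\le C\delta^2e^{(\lambda+5\eps)n}.
$$
Finally, $\dot c_n:=\tilde c_n-c_n=h'_n-h_n$ has norm at most $\delta e^{(\eps-\kappa)n}$.

The dotted quantities are linear in $(\bh,\bh')$, and their bounds hold for any pair of norm $\delta$. Define $D_p$ by applying the Leibniz rule to $q_0$ and to \eqref{e.series}. In the $n$-th term, the derivative is at most $C\delta e^{(11\eps-\kappa)n}$ and the remainder is at most $C\delta^2e^{(11\eps-\kappa)n}$. Both are summable.

In the special direction we have $\dot q=0$, $\dot\Pi_n=X\Pi_n$ for $n\ge1$, $\dot c_1=Xa'_1$, and $\dot c_n=0$ for $n\geq2$. Since $a_1'q_1=q_0+c_1q_1$, the derivative of \eqref{e.series} is $XH\iota$.
\end{proof}

\subsection{The invariance principle}

\begin{proposition}\label{p.inv}
Let $B:M\to GL(V)$ be continuous and $\kappa>0$. There are a set $M_0\subset M_{\rm reg}$ of full measure and probability measures $m_x$ on $\PP(E_x)$ such that, for $x,y\in M_0$:
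\begin{enumerate}[$\circ$]
\item if $\|B(f^{-n}x)-B(f^{-n}y)\|=O(e^{-\kappa n})$, then $(H^u_{xy})_*m_x=m_y$;
\item if $\|B(f^{n}x)-B(f^{n}y)\|=O(e^{-\kappa n})$, then $(H^s_{xy})_*m_x=m_y$.
\end{enumerate}
\end{proposition}

\begin{proof}
All the objects involved depend only on the sequence $(B(f^nx))_{n\in\mathbb Z}$. So we may assume that $f$ is the shift on sequences in a compact subset of $GL(V)$, and that $B(x)=x_0$. By the Krylov--Bogolyubov argument for measurable cocycles \cite[Section 1.5]{Arn98}, there is a measurable family $m_x$ on $\PP(E_x)$ with $B(x)_*m_x=m_{fx}$ almost everywhere.

Let $2^\theta=e^{\kappa/4}$. Let $\mathcal D_j$ be the partition of $\End(V)$ into dyadic cubes of side $2^{-\lfloor\theta j\rfloor}$, translated by a vector $t$ independent of $j$. These partitions are nested. Averaging over $t$, we can choose it so that
\begin{equation}\label{e.bdry}
\sum_j\mu\{x:\dist(x_{-j},\partial\mathcal D_j)\le e^{-\kappa j/2}\}<\infty .
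\end{equation}
Write $x\sim y$ if $x_{-j}$ and $y_{-j}$ lie in the same cube of $\mathcal D_j$ for every $j\ge1$. Let $\cB_0$ be the corresponding $\sigma$-algebra, and let $T=f^{-1}$. Then $x\sim y$ implies $Tx\sim Ty$, so $T^{-1}\cB_0\subset\cB_0$. The class of $f^nx$ determines the cube of $\mathcal D_{n-i}$ containing $x_i$ for $i<n$, so the $T^n\cB_0$ generate. Also, $x\sim y$ implies $\|x_{-j}-y_{-j}\|\le Ce^{-\kappa j/4}$ with a uniform $C$.

By measurable selection, choose for almost every $x$ a point $\bar x\in M_{\rm reg}$ with $\bar x\sim x$, and an isometry $\R^k\to E_{\bar x}$, both $\cB_0$-measurably. Compose this isometry with $H^u_{\bar xx}$ to get a frame $e(x):\R^k\to E_x$. Then $e(y)=H^u_{xy}e(x)$ when $x\sim y$. By \eqref{e.coc}, the cocycle
$$
L(x)=e(Tx)^{-1}B(Tx)^{-1}e(x)
$$
over $T$ is $\cB_0$-measurable.

It need not be integrable, so we induce. Fix a small $\eps$, and let $M_K\in\cB_0$ be the set where the backward sequence of $\bar x$ is regular with constant $K$. These sets exhaust $M$ mod $0$. By Lemma~\ref{l.hol}(c), used with $\kappa/4$, the norms $\|e^{\pm1}\|$ are bounded on $M_K$. Hence the first return cocycle of $L$ on $M_K$ is log-integrable, by Kac's lemma, and its exponents are equal. The return time is $\cB_0$-measurable, so the restriction of $\cB_0$ is decreasing and generating for the return map. By Theorem~\ref{t.led}, $e(x)^{-1}_*m_x$ is $\cB_0$-measurable mod $0$ on every $M_K$. In other words, $(H^u_{xy})_*m_x=m_y$ whenever $x\sim y$ lie outside a null set.

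Remove an invariant null set so that this property, the equivariance of $m$, and the Borel--Cantelli conclusion of \eqref{e.bdry} hold everywhere. If $\|x_{-j}-y_{-j}\|=O(e^{-\kappa j})$, then $x_{-j}$ and $y_{-j}$ share a cube of $\mathcal D_j$ for all large $j$. So $T^nx\sim T^ny$ for some $n$, and the first assertion follows by equivariance.

For the second assertion, make the same construction for the cocycle $B(f^{-1}x)^T$ over $f^{-1}$. It gives frames of $F_x^\perp$ and a cocycle $L$ over $f$. In the dual frames, $B|_E$ is represented by the inverse transpose of $L$. This has the same measurability and integrability properties, and its induced exponents are also equal. So Theorem~\ref{t.led} applies to the same family $m$, and we conclude as before.
\end{proof}

\section{Simplicity is typical}

We now assume the hypotheses of Theorem~\ref{t.B}. Put $\alpha'=\alpha$ if $r=0$ and $\alpha'=1$ otherwise, and put $\kappa=\alpha'\tau$. Fix $\ell\ge1$.

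\subsection{An algebraic obstruction}

\begin{lemma}\label{l.alg}
For $k\ge2$ there is a countable family of polynomials on $\End(\R^k)^{k^2+1}$ with the following property. Let $\pi_b:V\to\R^k$ and $\jmath_b:\R^k\to V$, for $0\le b\le k^2$, be linear maps. Suppose that the $\psi_b=\pi_b\jmath_b$ are invertible and preserve a common probability measure on $\PP(\R^k)$. Then, for some $P$ in the family, the function
$$
(G^0)^{k^2+1}\ni(g_b)_b\mapsto P\big((\pi_b\rho(g_b)\jmath_b)_b\big)
$$
vanishes at the identity, but not identically.
\end{lemma}

\begin{proof}
For $n\geq1$ let $P_n$ be the determinant of $\psi_1^n,\dots,\psi_{k^2}^n$, viewed as vectors in $\End(\R^k)$. Let $L_\psi$ be the operator on symmetric matrices given by
$$
L_\psi(S)=(\psi^k)^TS\psi^k-(\det\psi)^2S .
$$
The polynomial $P_0=\det\sum_{b=0}^{k^2}L_{\psi_b}^*L_{\psi_b}$ vanishes exactly when the $L_{\psi_b}$ have a common nonzero kernel. Our family is $\{P_n:n\geq0\}$.

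Let $\mathcal C_b$ be the closure of $\R\cdot\pi_b\rho(G^0)\jmath_b$. Normalized powers of a proximal element converge to a projection $\varpi$ of rank one. So $\mathcal C_b$ contains the maps $\pi_b\rho(g)\varpi\rho(g')\jmath_b$ with $g,g'\in G^0$. These span $\End(\R^k)$, because $\rho(G^0)$ is irreducible, $\pi_b$ is onto and $\jmath_b$ is injective. In particular their trace is a nonzero analytic function on the connected manifold $G^0\times G^0$. So those with nonzero trace are dense among them, and still span.

Choose $\phi_b\in\mathcal C_b$ of rank one and nonzero trace, with $\phi_1,\dots,\phi_{k^2}$ linearly independent. Since $\phi_b^n$ is a nonzero multiple of $\phi_b$, we have $P_n(\phi)\neq0$ for $n\ge1$. By homogeneity and continuity, none of these $P_n$ gives the zero function on the group. So we are done if $P_n(\psi)=0$ for some $n\geq1$.

Otherwise $\psi_1^n,\dots,\psi_{k^2}^n$ span $\End(\R^k)$ for every $n\geq1$. Then the $\psi_b$ preserve no finite union of nonzero proper subspaces, since suitable powers would have a common invariant subspace. By Lemma~\ref{l.fur} they preserve a positive definite $S_0$ up to scalars. Taking determinants to find the scalars, we get $L_{\psi_b}(S_0)=0$ for all $b$. Thus $P_0(\psi)=0$.

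If $L_{\psi_b}(S)=0$ for all $b\ge1$, then $S_0^{-1}S$ commutes with $\psi_1^k,\dots,\psi^k_{k^2}$, so $S$ is a multiple of $S_0$. On the other hand $L_{\phi_0}(S_0)\ne0$, because $\phi_0^k\neq0$ and $\det\phi_0=0$. By homogeneity and continuity, there is $g_0\in G^0$ with $L_{\pi_0\rho(g_0)\jmath_0}(S_0)\ne0$. The function given by $P_0$ is then nonzero at $(g_0,1,\dots,1)$.
\end{proof}

Let $A\in\cN$ and $B=\rho A$, and let $k\ge2$ be the multiplicity of the top exponent of $B$. Consider grids with $N=\ell(k^2+1)$. Almost every grid has its vertices in the set $M_0$ of Proposition~\ref{p.inv}. For such a grid, choose rational matrices $J_b,J_i':V\to\R^k$ which are invertible on $E_{x_{0b}}$ and on $F^\perp_{x_{i0}}$ respectively. Define $\iota_{ib}:\R^k\to V$ and $\pi_{ib}:V\to\R^k$ as follows:
\begin{enumerate}[$\circ$]
\item $(\iota_{0b},\iota_{1b})$ is the value of $\vartheta$, formed with $J_b$, at the backward sequences of $(x_{0b},x_{1b})$;
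\item $(\pi_{i0}^T,\pi_{ib}^T)$ is the value of $\vartheta$, formed with $J_i'$, at the forward sequences of $(x_{i0},x_{ib})$.
\end{enumerate}
The tuple $\Theta=(\iota_{ib},\pi_{ib})_{i,b}$ is a point of a finite-dimensional vector space. For $b\geq1$ and $X\in\fg$, let $\partial_{b,X}$ be the linear vector field on this space whose flow multiplies $\iota_{1b}$ by $\rho(e^{tX})$ and fixes the other coordinates.

\begin{proposition}\label{p.obs}
There is a countable family of polynomials, depending only on $\rho$, $k$ and $\ell$, with the following property. For every grid as above, there are $Q_1,\dots,Q_\ell$ in the family and indices $b_1,\dots,b_\ell\ge1$ such that, for each $j$:
\begin{enumerate}[{\rm(1)}]
\item $Q_j(\Theta)=0$;
\item the linear functional $X\mapsto\partial_{b_j,X}Q_j(\Theta)$ is nonzero;
\item $\partial_{b_{j},X}Q_{j'}\equiv0$ for all $j'\ne j$ and all $X$.
\end{enumerate}
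\end{proposition}

\begin{proof}
The map $\iota_{ib}$ has image $E_{x_{ib}}$ and $\pi_{ib}$ has kernel $F_{x_{ib}}$, so $T_{ib}=\pi_{ib}\iota_{ib}$ is invertible. By Proposition~\ref{p.inv}, the measure $m^u_b=(\iota_{ib}^{-1})_*m_{x_{ib}}$ does not depend on $i$, and $m_i^s=(\pi_{ib})_*m_{x_{ib}}$ does not depend on $b$. Moreover $T_{ib}$ sends $m^u_b$ to $m^s_i$. Hence the maps
$$
\psi_b=\pi_{1b}\jmath_b,\qquad\jmath_b=\iota_{1b}\adj(T_{0b})\,T_{00}\adj(T_{10})\qquad(1\le b\le N)
$$
all preserve $m_1^s$. Here $\adj$ is the adjugate matrix, so the $\psi_b$ are polynomial in $\Theta$.

Split $\{1,\dots,N\}$ into sets $I_1,\dots,I_\ell$ of size $k^2+1$. Lemma~\ref{l.alg}, applied to $(\psi_b)_{b\in I_j}$, gives a polynomial which vanishes at $\Theta$ but not on its orbit under the group $(G^0)^{I_j}$, acting on the $\iota_{1b}$ with $b\in I_j$. By analyticity, some iterated derivative of this polynomial is nonzero at $\Theta$, along fields $\partial_{b,X}$ with $b\in I_j$ and $X$ in a fixed basis of $\fg$. Take a shortest such derivative. Let $\partial_{b_j,X}$ be the field applied last, and let $Q_j$ be the polynomial to which it is applied. Then (1) and (2) hold. So does (3), because $Q_{j'}$ does not involve $\iota_{1b}$ for $b\in I_j$. Only countably many polynomials arise in this way.
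\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{t.B}}
Fix a chart, and write $B_v=\rho(e^vA_0)=e^{d\rho(v)}\rho(A_0)$. The map $v\mapsto B_v$ takes values in the Banach algebra $C^{0,\alpha'}(M,\End V)$. It is smooth, with derivatives bounded on bounded sets. Evaluating an element of this algebra along the half-orbits of a grid gives the pairs of sequences used to define $\Theta$. By \eqref{e.contract}, this evaluation is a bounded linear map for the norm $|\cdot|$, uniformly in the grid.

Fix the parameters, the matrices $J_b,J'_i$, and a tuple of polynomials $Q=(Q_1,\dots,Q_\ell)$. Call a grid $\omega$ \emph{admissible for $v$} if $\|v\|\le K$ and all the pairs given by $B_v$ and $\omega$ are admissible with respect to the corresponding matrices $J_b,J_i'$. Then $\Theta(v,\omega)$ is defined and bounded. Lemma~\ref{l.taylor} and the chain rule give a linear map $\Lambda_{v,\omega}:\cV\to\R^\ell$ with $\|\Lambda_{v,\omega}\|\le C$ and
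\begin{equation}\label{e.taylor}
\big\|Q(\Theta(v',\omega))-Q(\Theta(v,\omega))-\Lambda_{v,\omega}(v'-v)\big\|\le C\|v'-v\|^2
\end{equation}
whenever $\omega$ is also admissible for $v'$. The constant does not depend on $v$, $v'$ or $\omega$.

For $o$ in a countable dense subset of $M$ and small rational $\varrho>0$, fix a function $\phi_{o,\varrho}:M\to[0,1]$ equal to $1$ on the $\varrho$-ball about $o$ and to $0$ off the $2\varrho$-ball. We take it with Lipschitz constant $O(1/\varrho)$, and smooth if $M$ is a manifold. Let $\mathcal W\subset\cV$ be the countable set of maps $\phi_{o,\varrho}\,\xi$, with $\xi$ in a fixed basis of $\fg$.

A \emph{type} is a choice of $k$, of rational $\lambda,\gamma,\eps$, of an integer $K$, of rational matrices $J_b,J'_i$, of a tuple $Q$ from the family of Proposition~\ref{p.obs}, and of an $\ell$-dimensional space $W$ spanned by elements of $\mathcal W$. There are countably many types. A grid $\omega$ is \emph{adapted} to $v$, for a given type, if it is admissible for $v$ and
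\begin{equation}\label{e.adapted}
Q(\Theta(v,\omega))=0,\qquad\|\Lambda_{v,\omega}w\|\ge\|w\|/K\quad\text{for all }w\in W .
\end{equation}

\begin{lemma}\label{l.trans}
If $e^vA_0\in\cN$, then for some type there is a measurable set of positive measure consisting of grids adapted to $v$.
\end{lemma}

\begin{proof}
Take a grid satisfying Lemma~\ref{l.rec} and Proposition~\ref{p.obs}. It is admissible for a suitable rational choice of parameters, and $Q(\Theta)=0$. Put $z_j=f^{-1}x_{1b_j}$. The linear map
$$
\xi\mapsto\frac d{dt}\Big|_{t=0}e^{v(z_j)+t\xi}e^{-v(z_j)}
$$
is an automorphism of $\fg$. So some basis vector $\xi_j$ has an image $X_j$ with $\partial_{b_j,X_j}Q_j(\Theta)\ne0$. Let $w_j=\phi_{o,\varrho}\,\xi_j$, where $\dist(o,z_j)<\varrho$.

The derivative $\Delta$ of $B_v$ in the direction $w_j$ has H\"older norm $O(1/\varrho)$. It vanishes off the $3\varrho$-ball about $z_j$, and $\Delta(z_j)=d\rho(X_j)B_v(z_j)$. Evaluate $\Delta$ along the half-orbits of the grid. The point $z_j$ contributes the first entry of the backward sequence of $x_{1b_j}$. By the last assertion of Lemma~\ref{l.taylor}, this entry moves $\Theta$ exactly in the direction $\partial_{b_j,X_j}$.

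By Lemma~\ref{l.rec}, and since $f$ is Lipschitz, all other nonzero entries have index at least $c'\varrho^{-1/p}$ for some $c'>0$ and all small $\varrho$. Because of the factor $e^{-\eps n}$ in the norm, they form pairs of norm
$$
O\big(\varrho^{-1}\exp(-\eps c'\varrho^{-1/p})\big),
$$
which tends to $0$ with $\varrho$. Hence $\Lambda_{v,\omega}w_j$ tends to $\partial_{b_j,X_j}Q(\Theta)$. By Proposition~\ref{p.obs}, this is a nonzero multiple of the $j$-th coordinate vector. So for small $\varrho$ the vectors $\Lambda_{v,\omega}w_j$ are independent, and \eqref{e.adapted} holds after increasing $K$.

Thus almost every grid is adapted to $v$ for some type, with the Oseledets projections as the $P_n$. For each type this is a measurable condition on $\omega$, and there are countably many types.
\end{proof}

For each $k$, the measure algebra of $\bP$ is separable. So there are sets $\Omega_1,\Omega_2,\dots$ of positive measure such that every set of positive measure fills more than half of some $\Omega_n$. Assign to each $v$ with $e^vA_0\in\cN$ a type given by Lemma~\ref{l.trans}, and such an index $n$ for its set of adapted grids. This divides these $v$ into countably many classes, and \emph{any two elements of one class have a common adapted grid}.

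Fix a class and a closed complement $Y$ of its space $W$. Let $v,v'$ belong to the class, and write $v'-v=y+w$ with $y\in Y$ and $w\in W$. Apply \eqref{e.taylor} and \eqref{e.adapted} to a common adapted grid. We get $\|w\|/K\le C\|y\|+C\|y+w\|^2$. Since the class is bounded, it follows that
$$
\|w\|\le C'\|y\|+C'\|w\|^2,
$$
where $C'$ depends only on the class. Cut the class into finitely many pieces whose projections to $W$ have diameter at most $1/(2C')$. On each piece, $\|w\|\le2C'\|y\|$. So the piece is the graph of a Lipschitz map from a subset of $Y$ to $W$, and this map extends to $Y$ coordinate by coordinate. This proves that $\cN$ has $\sigma$-infinite codimension. In particular $\cN$ is meager.

The functions $\lambda_1(\rho A)$ and $(\lambda_1+\lambda_2)(\rho A)$ are infima of continuous functions of $A$, hence upper semicontinuous. So they are both continuous at every point of a residual set. Such a point, if it is not in $\cN$, has a neighborhood on which $\lambda_1>\lambda_2$. Since $\cN$ is meager and $C^{r,\alpha}(M,G)$ is a Baire space, these points are dense. Therefore $\cN$ is nowhere dense.\qed

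\subsection{Proofs of Theorem \ref{t.A} and Corollary \ref{c.C}}
Let $G$ be semisimple. For each simple restricted root $\chi$, Tits \cite{Tit71} (see also \cite[Chapter 6]{BQ16}) constructs an irreducible proximal representation whose two highest restricted weights differ by $\chi$. In this representation, $\lambda_1-\lambda_2$ is the value of $\chi$ on the Lyapunov vector. Applying Theorem~\ref{t.B} to these finitely many representations proves Corollary~\ref{c.C}(1).

In Theorem~\ref{t.A}, the measure has a product block by Lemma~\ref{l.block}. The symplectic case follows from Corollary~\ref{c.C}(1), the simple roots being $\lambda_j-\lambda_{j+1}$ for $j<d$ and $2\lambda_d$. For $GL(d,\R)$ and $SL(d,\R)$, apply Theorem~\ref{t.B} to $V=\bigwedge^j\R^d$ for $1\le j<d$. For $GL(d,\mathbb C)$ and $SL(d,\mathbb C)$, apply it to the real space of Hermitian operators on $\bigwedge^j\mathbb C^d$, with the action $H\mapsto gHg^*$. These representations are irreducible and proximal, and in each of them $\lambda_1(\rho A)-\lambda_2(\rho A)=\lambda_j(A)-\lambda_{j+1}(A)$.

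For Corollary~\ref{c.C}(2), let $R$ be a rectangle of positive measure. On $R$, the forward Birkhoff averages of continuous functions depend only on $u$, and the backward ones only on $s$. They agree almost everywhere, so by the product structure they are almost everywhere constant. Hence $R$ lies mod $0$ in one ergodic component, which has a product block by Lemma~\ref{l.block}. So $\mu$ has countably many ergodic components, and finitely many in the uniformly hyperbolic case. Apply the preceding paragraph to each of them.\qed

\section{The codimension is not locally infinite}

We now prove Theorem~\ref{t.D}. Let $\Sigma\subset\{0,1\}^{\mathbb Z}$ be the set of sequences without two consecutive $1$'s. Give it the metric $\dist(x,y)=2^{-\min\{|n|:x_n\ne y_n\}}$, the shift $f$, and the Parry measure $\mu$. Let $[i]=\{x:x_0=i\}$, and let $z$ be the sequence whose only $1$ is at the origin. For $x\in[1]$, let $g^+(x),g^-(x)\in[2,\infty]$ be the distances to the next and previous $1$. For $n\geq2$ put
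$$
Y_n=\{x:\dist(x,z)=2^{-n}\}=\{x\in[1]:\min(g^+(x),g^-(x))=n\}.
$$
For a small constant $\eta>0$, define
$$
A_0=\begin{pmatrix}1&0\\0&\eta^4/2\end{pmatrix}\text{ on }[0],\qquad
A_0=\begin{pmatrix}\dist(\cdot,z)^2&-1\\1&0\end{pmatrix}\text{ on }[1].
$$
This is a variant of an example of Velozo \cite{Vel20}. We remove the gap between its exponents by exchanging two invariant directions, a device used in \cite{Boc02,BV17}.

\subsection{Exchanging two directions}

\begin{lemma}\label{l.swap}
Let $B$ be sufficiently close to $A_0$ in $C^{0,1}$. Suppose that $B=\diag(p,q)$ on $[0]$, and that $B=\left(\begin{smallmatrix}a&b\\c&e\end{smallmatrix}\right)$ on $[1]$ with $a\ge\dist(\cdot,z)^2$. Then there are functions $a_n$ supported on $Y_n$, with $\|a_n\|_{0,1}\to0$, such that for large $n$ the cocycle $B_n$ obtained by replacing $a$ by $a_n$ on $Y_n$ has two equal exponents.
\end{lemma}

\begin{proof}
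We may assume that $0<q/p\le\eta^4$, that $\log(q/p)$ is $1$-Lipschitz, that $|b|,|c|\ge1/2$, and that the entries on $[1]$ have absolute value and Lipschitz constant at most $2$. Below, $C$ denotes absolute constants.

Fix $n$. For consecutive visits $y$ and $x=f^gy$ to $[1]$, put $\theta(x)=\prod_{j=1}^{g-1}(q/p)(f^{-j}x)$, so that $\theta(x)\le\eta^{2g}$. We look for functions $s,\sigma$ on $[1]$ satisfying
$$
s(x)=\theta(x)\Gamma(y),\qquad\sigma(y)=\theta(x)\Gamma^*(x),
$$
where
$$
\Gamma=\frac{c+es}{a+bs},\quad\Gamma^*=\frac{e\sigma-b}{a-c\sigma}\quad\text{off }Y_n,\qquad\quad
\Gamma=\frac eb,\quad\Gamma^*=0\quad\text{on }Y_n .
$$
We set $s=0$ where $g^-=\infty$, and $\sigma=0$ where $g^+=\infty$.

Consider the complete space of $1$-Lipschitz functions $s$ with $|s|\le\eta^{g^-}$, in the uniform metric. Let $\mathcal Ts(x)=\theta(x)\Gamma(y)$. If $y\in Y_m$, then $m\le g$ and $|bs(y)|\le2\eta^m\le4^{-m}/2$, so $(a+bs)(y)\ge4^{-g}/2$. Hence $|\Gamma(y)|\le C4^g$ and $|\partial\Gamma/\partial s|\le C16^g$. For small $\eta$, it follows that $|\mathcal Ts|\le\eta^{g^-}$ and that $\mathcal T$ contracts uniform distances. We claim that
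\begin{equation}\label{e.lip}
|\mathcal Ts(x)-\mathcal Ts(x')|\le(4\eta)^g\dist(x,x'),\qquad g=\min(g^-(x),g^-(x')).
\end{equation}
If $g^-(x)\ne g^-(x')$, then $\dist(x,x')\ge2^{-g}$ and the uniform bound suffices. Otherwise the previous visits $y,y'$ satisfy $\dist(y,y')\le2^g\dist(x,x')$, and $|\theta(x)-\theta(x')|\le\eta^{2g}2^g\dist(x,x')$. Also $|\Gamma(y)-\Gamma(y')|\le C16^g\dist(y,y')$. This is immediate if both points, or neither, lie in $Y_n$. If just one does, it follows from $\dist(y,y')\ge2^{-n}\ge2^{-g}$. So the left side of \eqref{e.lip} is at most $C(32\eta^2)^g\dist(x,x')$, which proves the claim.

Thus $\mathcal T$ has a fixed point $s$. Reversing time gives $\sigma$. On $Y_n$, both are bounded by $\eta^n$ and have Lipschitz constant at most $(4\eta)^n$. Define
$$
a_n=\big(-bs+\sigma(c+es)\big)1_{Y_n}.
$$
Since $Y_n$ is at distance at least $2^{-n}$ from its complement, $\|a_n\|_{0,1}\le C(4\eta)^n$.

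On $[1]$, consider the lines $L_1=\R(1,s)$ and $L_2=\R(\Gamma^*,1)$. By the defining equations, the first return cocycle of $B_n$ sends $(L_1,L_2)$ to $(L_1,L_2)$ at points off $Y_n$, and to $(L_2,L_1)$ at points of $Y_n$. The lines are distinct on $Y_n$, hence almost everywhere.

Suppose the exponents were distinct. Every invariant measure of the projective cocycle over $\mu$ would be carried by the two Oseledets lines, so these would be $L_1$ and $L_2$ in some order. Recording the order at the next visit to $[1]$ gives a measurable $\zeta:\Sigma\to\{\pm1\}$ with $\zeta\circ f=(-1)^{1_{Y_n}}\zeta$ almost everywhere.

Let $x,x'$ be typical points which agree in the coordinates $\ge-n$. Then $\zeta(f^jx)\zeta(f^jx')$ is independent of $j\geq0$. It equals $1$, because the two orbits are asymptotic and visit simultaneously, infinitely often, a compact set of measure greater than $1/2$ on which $\zeta$ is continuous. The same holds for points which agree in the coordinates $\le n$. By the product structure, $\zeta$ is almost everywhere a function of $x_{-n},\dots,x_n$. So the equation has a continuous solution. This is impossible, since the periodic orbit of the word $10^{n-1}$ visits $Y_n$ once per period.
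\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{t.D}}
Let $A_*=\diag(A_0,c_*I_2)$ with $c_*$ large. Its spectrum is not simple. Let $\cV$ now be the space of Lipschitz $4\times4$ matrix functions, and put $\mathcal L\xi=(\xi\circ f)A_*-A_*\xi$. Let $\cV_0\subset\cV$ consist of the block diagonal $v$ whose upper block is diagonal on $[0]$.

We claim that $\cV=\cV_0+\mathcal L\cV$. On the two off-diagonal blocks, $\mathcal L$ is invertible by a Neumann series, as $c_*$ is large. On $[0]$, it acts on the two off-diagonal entries of the upper block by $\xi\mapsto\frac{\eta^4}2\xi\circ f-\xi$ and $\xi\mapsto\xi\circ f-\frac{\eta^4}2\xi$. These operators are invertible on $C^{0,1}(\Sigma)$, which proves the claim. Consequently the convex cone
$$
\mathcal K=\{v+\mathcal L\xi:\ \xi\in\cV,\ v\in\cV_0,\ v_{11}(z)=0,\ v_{11}\ge0\text{ on }[1]\}
$$
spans a subspace of codimension at most one. Here $v_{11}$ is the upper left entry.

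Suppose that, near $A_*$, the non-simple cocycles lie in finitely many closed $C^1$ submanifolds of codimension at least two. Then there are finitely many bounded surjections $\Lambda_i:\cV\to\R^2$ such that
\begin{equation}\label{e.tangent}
\min_i\|\Lambda_i(B-A_*)\|=o(\|B-A_*\|)\quad\text{as $B\to A_*$ through non-simple cocycles}.
\end{equation}
No $\Lambda_i$ vanishes on $\mathcal K$. By convexity, there is $w=v+\mathcal L\xi\in\mathcal K$ with $\Lambda_iw\ne0$ for all $i$.

For small $t>0$, apply Lemma~\ref{l.swap} to the upper block of $A_*+tv$. It gives non-simple cocycles $A_*+tv+h_{t,n}$, where the only nonzero entry of $h_{t,n}$ is $-tv_{11}1_{Y_n}$ plus a term tending to $0$ in $C^{0,1}$ as $n\to\infty$. Since $|v_{11}|\le\|v\|\dist(\cdot,z)$, all finite sums $\sum\pm v_{11}1_{Y_n}$ are uniformly bounded in $C^{0,1}$. So the sequence $v_{11}1_{Y_n}$ is bounded and tends weakly to $0$. We may therefore choose $n=n(t)$ with $\|h_{t,n}\|=O(t)$ and $\Lambda_ih_{t,n}=o(t)$ for all $i$. The conjugated cocycle
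$$
(I+t\,\xi\circ f)(A_*+tv+h_{t,n})(I+t\xi)^{-1}=A_*+tw+h_{t,n}+O(t^2)
$$
is non-simple. As $t\to0$, this contradicts \eqref{e.tangent}.

This proves the theorem for $GL(4,\R)$. The case of $SL(4,\R)$ follows, because near $A_*$ the map $A\mapsto(\det A)^{-1/4}A$ is a submersion onto $C^{0,1}(\Sigma,SL(4,\R))$ which does not change multiplicities.\qed

\begin{remark}
The example also lives on a surface $M$. Realize $\Sigma$ inside an affine horseshoe with rates $4^{\pm1}$, so that the Riemannian distance on $\Sigma$ is comparable to $\dist^2$. Restriction then maps $C^{0,1/2}(M)$ onto $C^{0,1}(\Sigma)$, and Whitney's extension operator is a bounded right inverse. Extend $A_*$ to an invertible cocycle on $M$, extend the perturbations by this operator, and add to $\mathcal K$ all maps vanishing on $\Sigma$. The same proof then applies in $C^{0,1/2}(M,GL(4,\R))$.
\end{remark}

\end{document}
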